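\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\RequirePackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Aut{\mathrm{Aut}}
\newcommand\Stab{\mathrm{Stab}}
\newcommand\sA{{\mathcal A}}
\newcommand\sC{{\mathcal C}}
\newcommand\sF{{\mathcal F}}
\newcommand\sH{{\mathcal H}}
\newcommand\sQ{{\mathcal Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\g{\gamma}
\newcommand\de{\delta}
\newcommand\eps{\epsilon}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
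\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\De{\Delta}
\newcommand\Ga{\Gamma}
\newcommand\qq{\qquad}
\newcommand\oo{\infty}
\newcommand\es{\varnothing}
\newcommand\id{{\bf 1}}
\newcommand\normal{\trianglelefteq}
\newcommand\hdi{$\sH$-difference-invariant}
\renewcommand\O{\mathrm{O}}

\newcounter{mycount}
\newenvironment{letlist}{\begin{list}{\rm(\alph{mycount})}%
   {\usecounter{mycount}\labelwidth=1cm\itemsep 0pt}}{\end{list}}
\newenvironment{Alist}{\begin{list}{\Alph{mycount}.}%
   {\usecounter{mycount}\labelwidth=1cm\itemsep 0pt}}{\end{list}}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Locality without height functions]{Locality of connective constants\\
without height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number $\si_n$ of $n$-step self-avoiding walks on an infinite transitive
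graph has an exponential growth rate $\mu$, called the connective constant.
Benjamini conjectured that $\mu$ is continuous under local convergence of such
graphs. Grimmett and Li proved this for graphs that carry height functions with
uniformly bounded parameters. We prove the conjecture in full.

The proof shows that the Hammersley--Welsh bound
$\mu^n\le\si_n\le e^{C\sqrt n}\mu^n$ holds on every infinite, connected,
locally finite, quasi-transitive graph, with $C$ depending only on the maximum
degree and the number of orbits. Thus the connective constants of two infinite
transitive graphs with the same ball of radius $K$ differ by $\O(K^{-1/2})$.
On unimodular graphs of superpolynomial growth, the factor $e^{C\sqrt n}$ is
improved to $\exp(n^{\mathrm{o}(1)})$, and on those of exponential growth to
$\exp(C(\log n)^3)$.
\end{abstract}

\maketitle

\section{Introduction, and summary of results}

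Our aim is to show that the connective constant of an infinite transitive graph
is determined, to any prescribed accuracy, by a ball whose radius depends only
on that accuracy and on the degree. The continuity of the connective constant
under local convergence was conjectured by Benjamini \cite[Conj.\ 2.3]{Ben}. It
is the counterpart for self-avoiding walks (SAWs) of Schramm's locality
conjecture for percolation, which was proved by Easo and Hutchcroft \cite{EH}.

Let $\si_n$ be the number of $n$-step SAWs from a vertex of an infinite
transitive graph $G$, and let $\mu(G)=\lim_n\si_n^{1/n}$. Submultiplicativity
gives $\mu\le\si_n^{1/n}$, so that a finite ball always supplies an upper bound
for $\mu$. The difficulty lies in finding a matching lower bound. For $\ZZ^d$,
Hammersley and Welsh \cite{HW} proved that
\begin{equation}\label{eq:hw0}
\si_n\le e^{C\sqrt n}\mu^n,
\end{equation}
by cutting a SAW into `bridges' and stacking these along a coordinate axis.

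Grimmett and Li \cite{GL-loc} replaced the coordinate by a `unimodular graph
height function'. They proved locality along sequences of graphs that possess
such functions, subject to uniform bounds on two associated parameters. In
\cite{GL-Cay}, which is our starting point, they constructed height functions
on many Cayley graphs, including those of virtually solvable groups. The
construction was extended to elementary amenable groups in \cite{GL-amen}, and
Lindorfer \cite{Lin} removed the assumption of unimodularity from the locality
theorem. See \cite{SXZ} for a related result on Cayley graphs. These methods
cannot reach the full conjecture, since there is no graph height function on
the Cayley graphs of the Grigorchuk and Higman groups (see \cite{GL-amen}, and
also \cite{AB}). Nor does the existence of height functions settle the
question, since their parameters need not remain bounded along a convergent
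sequence.

Our principal result, Theorem \ref{thm:hw}, is that \eqref{eq:hw0} holds for
\emph{every} infinite, connected, locally finite, transitive graph, with $C$
depending on the degree alone. It follows that, if two such graphs have
isomorphic balls of radius $K\ge1$, then
\begin{equation}\label{eq:loc0}
|\log\mu(G)-\log\mu(G')|\le \frac{C}{\sqrt K}.
\end{equation}
This proves Benjamini's conjecture, with the same rate as was obtained in
\cite{GL-loc} in the presence of height functions. The results extend to
quasi-transitive graphs with a bounded number of orbits, and they are false
without such a bound.

There are two arguments, one for graphs of fast growth and one for the rest.
When balls are large, we cut a SAW into a few pieces whose ends are accessible
from far away, and we rejoin the pieces of two SAWs by random geodesics. This
shows that $\si_n$ is approximately supermultiplicative, and it uses no height
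function. When some ball of large radius has only polynomial volume, the
structure theorem of Tessera and Tointon \cite{TT} provides a rudimentary height
function, with no control over its increments. We show that this suffices for
\eqref{eq:hw0} with a uniform constant. The use of \cite{TT} to separate slow
from fast growth is borrowed from work on the locality of percolation
\cite{CMT,EH}.

Notation is fixed in Section \ref{sec:not}, and the main theorems are stated in
Section \ref{sec:loc}. The conclusions of the two arguments above appear in
Section \ref{sec:two} as Theorems \ref{thm:height} and \ref{thm:growth}, and
Theorem \ref{thm:hw} is deduced there. Section \ref{sec:Cay} contains
applications to Cayley graphs and to graphs of large girth. Theorems
\ref{thm:height} and \ref{thm:growth} are proved in Sections \ref{sec:pfh} and
\ref{sec:pfg}.

\section{Graphs, self-avoiding walks, and unimodularity}\label{sec:not}

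Throughout, a graph $G=(V,E)$ is simple, infinite, connected, and locally
finite, and has a root $\id$. We write $u\sim v$ for adjacency, $d_G$ for
graph-distance, and $S_r(v)$ for the set of vertices within distance $r$ of $v$.
The rooted graph induced by $S_r(\id)$ is denoted $S_r(G)$. A sequence $G_m$
\emph{converges locally} to $G$ if, for each $r$, there is a rooted isomorphism
$S_r(G_m)\simeq S_r(G)$ for all large $m$.

For integers $\De\ge2$ and $M\ge1$, let $\sQ_{\De,M}$ be the set of graphs with
degrees at most $\De$ whose automorphism group $\Aut(G)$ has at most $M$ orbits
on $V$. The case $M=1$ is that of \emph{transitive} graphs. When degrees are at
most $\De$, there are at most $\De^{r+1}$ walks of length at most $r$ from any
vertex, and in particular $|S_r(v)|\le\De^{r+1}$.

Suppose $\sH\le\Aut(G)$ has at most $M$ orbits. Every vertex $v$ lies in a
connected set $F$ containing exactly one vertex from each orbit, which we call a
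\emph{fundamental set}. Indeed, let $F\ni v$ be maximal among connected sets
that meet no orbit twice. If $F$ missed an orbit, some edge would join an orbit
that meets $F$ to one that does not, and a translate of this edge would enlarge
$F$. It follows that
\begin{equation}\label{eq:dense}
\text{every orbit of $\sH$ meets $S_{M-1}(v)$, for every $v\in V$.}
\end{equation}

A walk $\pi=(\pi_0,\dots,\pi_n)$ has length $|\pi|=n$, and is a \emph{SAW} if
its vertices are distinct. We write $\pi[i,j]=(\pi_i,\dots,\pi_j)$, and
$\pi^{-1}$ for the reversed walk. Juxtaposition of walks denotes concatenation,
and in set-theoretic expressions a walk stands for its vertex-set. Let
$G\in\sQ_{\De,M}$, let $\si_n(v)$ be the number of $n$-step SAWs from $v$, and
let $\si_n=\si_n(G)=\max_v\si_n(v)$. Since $\si_{m+n}\le\si_m\si_n$, the
\emph{connective constant}
\begin{equation}\label{eq:mu}
\mu=\mu(G):=\lim_{n\to\oo}\si_n^{1/n}=\inf_{n\ge1}\si_n^{1/n}
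\end{equation}
exists, and $1\le\mu\le\De$. By \cite{Ham}, it is also the limit of
$\si_n(v)^{1/n}$ for each $v$.

As in \cite{GL-Cay}, a function $h:V\to\RR$ is called \emph{\hdi} if
$$
h(\g u)-h(\g v)=h(u)-h(v),\qq u,v\in V,\ \g\in\sH.
$$
In this case, $\chi(\g):=h(\g v)-h(v)$ does not depend on $v$, and
$\chi:\sH\to\RR$ is a homomorphism that vanishes on every $\g$ having a fixed
vertex. If $\sH$ has finitely many orbits, $h$ is unbounded if and only if
$\chi\ne0$.

Let $\Ga=\Aut(G)$, and let $\Stab_v$ be the stabilizer of $v$ in $\Ga$. By
\cite[Thm 8.10]{LyP}, there exists $\psi:V\to(0,\oo)$ such that
\begin{equation}\label{eq:mod}
\frac{\psi(u)}{\psi(v)}=\frac{|\Stab_uv|}{|\Stab_vu|},\qq u,v\in V.
\end{equation}
We call $G$ \emph{unimodular} if $\psi$ is constant on each orbit of $\Ga$.
Cayley graphs are unimodular; see \cite[Sect.\ 8.2]{LyP}. Part (b) of the next
lemma is the form of the mass-transport principle that we shall need.

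\begin{lemma}\label{lem:mtp}
Let $G\in\sQ_{\De,M}$ and $\Ga=\Aut(G)$.
\begin{letlist}
\item If $G$ is not unimodular, $\log\psi$ is unbounded and
$\Ga$-difference-invariant.
\item Let $G$ be unimodular, and let $f:V^2\to[0,\oo)$ satisfy
$f(\g u,\g v)=f(u,v)$ for $\g\in\Ga$. If $\sum_vf(u,v)\le b$ for all $u$, then
$\sum_uf(u,v)\le M\De^{M-1}b$ for all $v$.
\end{letlist}
\end{lemma}

\begin{proof}
(a) The right side of \eqref{eq:mod} is $\Ga$-invariant. The homomorphism
associated with $\log\psi$ is non-zero, since $\psi$ is non-constant on some
orbit.

(b) By \eqref{eq:mod}, $\psi(v)\le\De\psi(u)$ when $u\sim v$. By
\eqref{eq:dense} and unimodularity, $\psi(v)\le\De^{M-1}\psi(u)$ for all $u,v$.
Fix $o,v\in V$, let $P$ be an orbit of $\Ga$ on $\Ga o\times\Ga v$, and choose
$u$ with $(u,v)\in P$. Then
$$
|\{u':(u',v)\in P\}|=|\Stab_vu|\le\De^{M-1}|\Stab_uv|
=\De^{M-1}|\{v':(o,v')\in P\}|.
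$$
Multiply by the value of $f$ on $P$ and sum over $P$, to obtain
$\sum_{u\in\Ga o}f(u,v)\le\De^{M-1}b$. Now sum over the orbits $\Ga o$.
\end{proof}

\section{The locality theorem}\label{sec:loc}

We state first the uniform estimate, whose proof is completed in Section
\ref{sec:two}. The locality theorem is derived from it at the end of this
section.

\begin{theorem}[Uniform Hammersley--Welsh bound]\label{thm:hw}
For $\De\ge2$ and $M\ge1$, there exists $C=C(\De,M)<\oo$ such that every
$G\in\sQ_{\De,M}$ satisfies
$$
\mu(G)^n\le\si_n(G)\le e^{C\sqrt n}\mu(G)^n,\qq n\ge1.
$$
\end{theorem}

\begin{theorem}[Locality]\label{thm:loc}
\mbox{}
\begin{letlist}
\item If $G,G'\in\sQ_{\De,M}$ and $S_K(G)\simeq S_K(G')$ for some $K\ge M$, then
$$
|\log\mu(G)-\log\mu(G')|\le\frac{C(\De,M)}{\sqrt{K-M+1}}.
$$
\item Let $G,G_1,G_2,\dots$ be infinite, connected, locally finite, transitive
graphs. If $G_m$ converges locally to $G$, then $\mu(G_m)\to\mu(G)$.
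\end{letlist}
\end{theorem}

Theorem \ref{thm:loc} contains \cite[Thm 3.3(b)]{GL-Cay}. It contains also the
quasi-transitive version \cite[Thm 5.1]{GL-loc}, whose hypotheses imply uniform
bounds on degrees and on numbers of orbits. The next example shows that a bound
on the number of orbits is needed.

\begin{example}
At each vertex of the line $\ZZ$, attach a copy of the box
$[-m,m]^2\cap\ZZ^2$ by one of its corners, and place the root at the centre of
one box. The resulting graphs $G_m$ are quasi-transitive with maximum degree
$4$, and they converge locally to $\ZZ^2$. A SAW on $G_m$ can be away from the
line only during initial and final segments of bounded length. Therefore
$\mu(G_m)=1$, whereas $\mu(\ZZ^2)\ge2$.
\end{example}

\begin{remark}\label{rem:const}
Bounds smaller than \eqref{eq:hw0} are known for particular graphs. See, for
example, \cite{HS,Hut18,Lu} for the hypercubic lattices, and \cite{Hut19} for
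graphs with a transitive, non-unimodular group of automorphisms. We do not claim
that the exponent $\frac12$ is optimal. The constant $C$ is not explicit,
because the constants of Theorem \ref{thm:tt} below are ineffective. All other
steps of the proof are effective.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
(a) Let $n=K-M+1$. By \eqref{eq:dense}, in each graph $\si_n$ is the maximum of
$\si_n(v)$ over $v\in S_{M-1}(\id)$. An $n$-step walk from such $v$ stays in
$S_K(\id)$, so that $\si_n(G)=\si_n(G')$. With $a=n^{-1}\log\si_n(G)$, Theorem
\ref{thm:hw} places both $\log\mu(G)$ and $\log\mu(G')$ in $[a-C/\sqrt n,a]$.

(b) For large $m$, the graphs $G_m$ and $G$ have equal degree, and (a) applies
with $M=1$.
\end{proof}

\section{Weak height functions and volume growth}\label{sec:two}

Theorem \ref{thm:hw} is obtained from two estimates, together with a dichotomy
which ensures that one of them always applies. The first estimate concerns the
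following notion.

\begin{definition}\label{def:whf}
A \emph{weak height function} on $G$ is a pair $(h,\sH)$ such that
$\sH\le\Aut(G)$ has finitely many orbits, and $h:V\to\RR$ is unbounded and \hdi.
\end{definition}

Every graph height function in the sense of \cite[Defn 3.1]{GL-Cay} is a weak
height function. Here $h$ need not be integer-valued, and a vertex need not have
a higher or a lower neighbour. The essential feature of the next theorem is that
its constant does not depend on $h$.

\begin{theorem}\label{thm:height}
There exists $C_1=C_1(\De,M)$ such that the following holds. If $G$ has degrees
at most $\De$, and has a weak height function $(h,\sH)$ for which $\sH$ has at
most $M$ orbits, then $\si_n\le e^{C_1\sqrt n}\mu^n$ for $n\ge1$.
\end{theorem}

The second estimate is expressed in terms of the radius
$$
\rho(n):=\min\bigl\{r:|S_r(\id)|\ge n^7\bigr\}.
$$

\begin{theorem}\label{thm:growth}
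There exists $C_2=C_2(\De,M)$ such that, for unimodular $G\in\sQ_{\De,M}$ and
$n\ge2$,
\begin{equation}\label{eq:growth}
\log\frac{\si_n}{\mu^n}\le C_2\sum_{j=0}^\oo2^{-j}\rho(2^jn)^2\log(2^jn).
\end{equation}
In particular, the following hold for $c>0$.
\begin{letlist}
\item If $|S_r(\id)|\ge cr^d$ for all $r\ge1$, where $d>14$, then
$\si_n\le\mu^n\exp(C_3n^{14/d}\log n)$ for some $C_3=C_3(\De,M,c,d)$.
\item If $|S_r(\id)|\ge e^{cr}$ for all $r\ge1$, then
$\si_n\le\mu^n\exp(C_4(\log n)^3)$ for some $C_4=C_4(\De,M,c)$.
\end{letlist}
\end{theorem}

By part (a), $\si_n\le\mu^n\exp(n^{\mathrm{o}(1)})$ on every Cayley graph of
superpolynomial growth, including those of the Grigorchuk and Higman groups.
Since $\si_n=\O(\mu^n)$ on non-unimodular transitive graphs \cite{Hut19}, the
same bound holds on every transitive graph of superpolynomial growth.

Here is the dichotomy.

\begin{proposition}\label{prop:dich}
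There exist an absolute constant $J$, and $c=c(M)>0$, such that every
$G\in\sQ_{\De,M}$ satisfies at least one of the following:
\begin{letlist}
\item $G$ has a weak height function $(h,\sH)$ for which $\sH$ has at most $JM$
orbits,
\item $G$ is unimodular, and $|S_r(\id)|\ge cr^{35}$ for all $r\ge1$.
\end{letlist}
\end{proposition}

Its proof uses the finitary form of the theorems of Gromov and Trofimov due to
Tessera and Tointon, which builds on the work of Breuillard, Green, and Tao
\cite{BGT}. We quote only the part that we need, taking $d=35$ and
$\la=\frac12$ in their statement.

\begin{theorem}[{\cite[Cor.\ 2.4]{TT}}]\label{thm:tt}
There exist positive integers $s_0$, $J$ with the following property. Let $G^*$
be a connected, locally finite graph, and let $\Ga^*\le\Aut(G^*)$ act
transitively. Suppose that, for some integer $s\ge s_0$, the balls of $G^*$ with
radius $s$ have at most $s^{35}$ vertices. Then there exists $N\normal\Ga^*$,
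with finite orbits, such that $\Ga^*/N$ is finitely generated, has a nilpotent
subgroup of index at most $J$, and acts with finite stabilizers on the set of
orbits of $N$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:dich}]
Let $\Ga=\Aut(G)$. If $G$ is not unimodular, (a) holds by Lemma
\ref{lem:mtp}(a). Assume that $G$ is unimodular. Let $G^*$ have vertex-set
$\Ga\id$, with distinct $u,v$ adjacent when $d_G(u,v)\le2M$. This graph is
locally finite, and by \eqref{eq:dense} it is infinite and connected. The image
$\Ga^*$ of $\Ga$ in $\Aut(G^*)$ acts transitively.

Suppose that, for every $s\ge s_0$, the balls of $G^*$ with radius $s$ have more
than $s^{35}$ vertices. Then
$|S_r(\id)|\ge\lfloor r/(2M)\rfloor^{35}\ge(r/(4M))^{35}$ for $r\ge2Ms_0$, and
(b) holds with $c=(4Ms_0)^{-35}$.

Otherwise, let $N$ be as in Theorem \ref{thm:tt}, and let $\Lambda\le\Ga^*/N$ be
nilpotent with index at most $J$. The group $\Ga^*/N$ is infinite, since it
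permutes the infinitely many orbits of $N$ transitively. Thus $\Lambda$ is an
infinite, finitely generated, nilpotent group. Such a group has infinite
abelianization, and hence maps onto $\ZZ$ (see \cite[Sect.\ 5.2]{Rob}). Let
$\sH$ be the preimage of $\Lambda$ in $\Ga$, and let $\chi:\sH\to\ZZ$ be the
resulting surjective homomorphism. Since $[\Ga:\sH]\le J$, the group $\sH$ has
at most $JM$ orbits on $V$.

If $\g\in\sH$ fixes a vertex of $G$ then, by local finiteness, some positive
power of $\g$ fixes $\id$. The image of this power in $\Ga^*/N$ lies in a finite
stabilizer, whence $\chi(\g)=0$. We may therefore define $h(\g o)=\chi(\g)$, for
$\g\in\sH$ and $o$ in a set of representatives of the orbits of $\sH$. Then
$h(\g v)=h(v)+\chi(\g)$ for all $v\in V$, and $(h,\sH)$ is a weak height
function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hw}]
The lower bound holds by \eqref{eq:mu}. In case (a) of Proposition
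\ref{prop:dich}, the upper bound holds with constant $C_1(\De,JM)$, by Theorem
\ref{thm:height}. In case (b), Theorem \ref{thm:growth}(a) gives
$\si_n\le\mu^n\exp(C_3n^{2/5}\log n)$ for $n\ge2$, where $C_3$ depends only on
$\De$ and $M$. This suffices, since $n^{2/5}\log n\le10\sqrt n$ and
$\si_1\le\De$.
\end{proof}

\section{Connective constants of Cayley graphs, and girth}\label{sec:Cay}

We record some consequences for transitive graphs. In this section,
$C=C(\De,1)$. Let $\Ga$ be an infinite group with a finite, symmetric generator
set $S$ not containing the identity, let $G$ be its Cayley graph, and let
$\De=|S|$. The first corollary concerns the addition of relators.

\begin{corollary}\label{cor:quot}
Let $N\normal\Ga$ have infinite index, and suppose every non-identity element of
$N$ has word-length at least $l\ge4$. The Cayley graph $G_N$ of $\Ga/N$, with
respect to the image of $S$, satisfies
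$$
|\log\mu(G)-\log\mu(G_N)|\le C\sqrt{5/l}.
$$
\end{corollary}

\begin{remark}
Convergence under the addition of a relator $t^m$, as $m\to\oo$, is considered
in \cite[Thm 6.1]{GL-Cay} for finitely presented groups with first Betti number
at least $2$. Corollary \ref{cor:quot} allows any group and any relators, so
long as the quotients are infinite and $l\to\oo$.

The condition $l\to\oo$ does not follow from $t$ having infinite order, and it
should be understood in that theorem also. For example, let
$\Ga=\ZZ^2\times\Lambda$, where $\Lambda$ is a finitely presented simple group
containing an element $t$ of infinite order. Take the standard generators of
$\ZZ^2$ together with generators of $\Lambda$. Each relator $t^m$ collapses $G$
to $\ZZ^2$, whereas $G$ contains a copy of $\ZZ^3$.
\end{remark}

The approximation of $\mu(G)$ is discussed in \cite[Sect.\ 6]{GL-Cay}, where the
convergent lower bounds require a height function. This requirement may now be
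dropped.

\begin{corollary}\label{cor:comp}
If $\Ga$ has solvable word problem, $\mu(G)$ is a computable real number.
\end{corollary}

It is asked in \cite{GL-cubic} whether every infinite, transitive, cubic graph
has connective constant at least $\frac12(1+\sqrt5)$; see \cite{Gri} for recent
progress. By part (a) of the next corollary, this is so whenever the girth
exceeds some absolute constant.

\begin{corollary}\label{cor:girth}
Let $\De\ge3$.
\begin{letlist}
\item A transitive graph with degree $\De$ and girth $g<\oo$ satisfies
$\mu\ge(\De-1)e^{-C/\sqrt{g-1}}$.
\item The set of connective constants of transitive graphs with degree $\De$ is
compact. In particular, it has a least element.
\end{letlist}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:quot}]
Let $K=\lfloor l/2\rfloor-1\ge l/5$. Since $2K+1<l$, the quotient map is an
isomorphism from $S_K(G)$ to $S_K(G_N)$. Apply Theorem \ref{thm:loc}(a).
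\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:comp}]
The sequence $\si_n$ is computable. Fix an integer $C'\ge C$. By Theorem
\ref{thm:hw}, $0\le\si_n^{1/n}-\mu\le\De C'/\sqrt n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:girth}]
(a) Non-backtracking walks of length $g-1$ are self-avoiding, so that
$\si_{g-1}\ge(\De-1)^{g-1}$. Apply Theorem \ref{thm:hw}.

(b) By diagonal selection, any sequence of such graphs has a locally convergent
subsequence. The limit is infinite, and its rooted balls of any given radius are
all isomorphic. It is therefore transitive, by a further diagonal selection.
Apply Theorem \ref{thm:loc}(b).
\end{proof}

\section{Proof of Theorem \ref{thm:height}}\label{sec:pfh}

Let $G$ and $\sH$ be as in the theorem. The proof has three steps.
\begin{Alist}
\item (Lemma \ref{lem:normal}) The height function is put into a normal form.
\item (Lemma \ref{lem:cross}) A class of SAWs called `crossings' is shown to
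have bounded total weight at $1/\mu$, for each value of the span.
\item (Lemma \ref{lem:dec1}) A SAW is cut into crossings, with boundedly many of
each span.
\end{Alist}
The outline is that of Hammersley and Welsh \cite{HW}, and step B adapts an
argument of Kesten \cite{Kes}. As in \cite{Hut19,Lin}, upward and downward
pieces are counted separately, so that unimodularity is not needed. The further
work is needed to make the bounds independent of $h$.

Given $h:V\to\RR$, an \emph{ascent} from $v$ is a SAW $(w_0,\dots,w_l)$ with
$w_0=v$ and $1\le l\le M$, such that
$$
h(w_0)=\dots=h(w_{l-1}),\qq h(w_l)=h(v)+1.
$$
A \emph{descent} is defined likewise, with $h(w_l)=h(v)-1$.

\begin{lemma}\label{lem:normal}
There exists an \hdi\ function $h:V\to\RR$ such that:
\begin{letlist}
\item $|h(u)-h(v)|\le1$ whenever $u\sim v$,
\item every vertex is joined to every orbit of $\sH$ by a SAW, of length at most
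$M-1$, on which $h$ is constant,
\item from every vertex there exist an ascent and a descent.
\end{letlist}
\end{lemma}

\begin{proof}
Let $\chi\ne0$ be the homomorphism associated with the given weak height
function, and let $F$ be a fundamental set for $\sH$. Define $h(\g v)=\chi(\g)$
for $\g\in\sH$, $v\in F$. This is consistent since $\chi$ vanishes on
stabilizers, and $h$ is \hdi\ and non-constant. There are finitely many orbits
of edges, so the maximum of $|h(u)-h(v)|$ over $u\sim v$ is attained, and is
positive. Rescale $h$ to make this maximum $1$, which gives (a).

Every vertex lies in some $\g F$. This set is connected, has at most $M$
vertices, meets every orbit, and has constant height. This gives (b). Finally,
choose $a\sim b$ with $h(b)=h(a)+1$. Every vertex of $\sH a$ has a neighbour
higher by exactly $1$, and every vertex of $\sH b$ has a neighbour lower by
exactly $1$. Thus (c) follows from (b).
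\end{proof}

We work henceforth with this $h$. The \emph{level} of $v$ is
$L(v)=\lfloor h(v)\rfloor$, and the \emph{span} of a SAW is the difference
between its highest and lowest levels. The function $L$ need not be \hdi. It
changes by at most $1$ along an edge, so that the span of a SAW is no greater
than its length.

Let $v$ be a vertex of a SAW $\pi$. If $v$ is in the highest level of $\pi$, an
\emph{upper exit} of $\pi$ at $v$ is an ascent from $v$ that meets $\pi$ only at
$v$. A \emph{lower exit} is defined in the same way, using the lowest level and
a descent. We note two properties.
\begin{itemize}
\item[(E1)] Let $\la$ be an ascent from a vertex of $\pi$ in its highest level.
The final vertex of $\la$ is not in $\pi$, and the part of $\la$ starting from
its last vertex in $\pi$ is an upper exit of $\pi$. The corresponding statement
holds for descents.
\item[(E2)] An exit of $\pi$ at $v$ is an exit of every subwalk of $\pi$
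containing $v$.
\end{itemize}
A \emph{crossing} is a SAW with a lower exit at one endvertex and an upper exit
at the other, these exits being vertex-disjoint. The reversal of a crossing is a
crossing. Let $\sC_s(v)$ be the set of crossings with span $s$ that start at
$v$.

\begin{lemma}\label{lem:cross}
With $A=2M\De^{4M+1}$, we have that
$$
\sum_{\pi\in\sC_s(v)}\mu^{-|\pi|}\le A,\qq v\in V,\ s\ge0.
$$
\end{lemma}

\begin{proof}
Fix a descent $\al$ from $v$, with final vertex $v'$. Let $\sC$ be the set of
$\pi\in\sC_s(v)$ that have $\al$ as a lower exit, and have an upper exit
disjoint from $\al$ at their final vertex. We claim that
\begin{equation}\label{eq:claim}
\sum_{\pi\in\sC}\mu^{-|\pi|}\le M\De^{3M}.
\end{equation}
The same proof, with up and down interchanged, applies when $\al$ is an ascent.
There are at most $\De^{M+1}$ choices for $\al$ of each type, so the lemma
follows from \eqref{eq:claim}.

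For each $w\in V$, fix a SAW $\nu_w$ from $w$ to $\sH v'$ as in Lemma
\ref{lem:normal}(b). For each $\pi\in\sC$, choose an upper exit $\om$ as above,
with final vertex $w$ say, and set
$$
\widehat\pi=\al^{-1}\pi\,\om\,\nu_w.
$$
The initial vertex $v'$ of $\widehat\pi$ has level $L(v)-1$. The vertices of
$\nu_w$ have a common height, and their level is $L(v)+s+1$. All other vertices
have levels in $[L(v),L(v)+s]$. It follows that $\be=\widehat\pi$ is a SAW from
$v'$ to $\sH v'$, and that it is a \emph{bridge} in the sense that
\begin{equation}\label{eq:bridge}
h(\be_0)<h(\be_i)\le h(\be_{|\be|}),\qq 1\le i\le|\be|.
\end{equation}
Furthermore $|\widehat\pi|\le|\pi|+3M$. The map $\pi\mapsto\widehat\pi$ is at
most $M$-to-one, since $\widehat\pi$ and $|\om|$ determine $\pi$.

Let $\sF=\{\widehat\pi:\pi\in\sC\}$. No member of $\sF$ is a proper initial
segment of another, because each member ends exactly $|\nu_w|$ steps after its
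first vertex $w$ in level $L(v)+s+1$.

For $u\in\sH v'$, fix $\g_u\in\sH$ with $\g_uv'=u$. Given
$\be^1,\dots,\be^k\in\sF$, we build a walk from $v'$ in $k$ stages: at stage
$i$, if the current endvertex is $u$, we append $\g_u\be^i$. Property
\eqref{eq:bridge} is preserved by $\sH$, so the outcome is a SAW. By the
previous paragraph, $\be^1,\dots,\be^k$ may be recovered from it in turn. Hence,
for $0<x<1/\mu$ and all $k\ge1$,
$$
\Bigl(\sum_{\be\in\sF}x^{|\be|}\Bigr)^k\le\sum_{n=0}^\oo\si_nx^n<\oo.
$$
Therefore $\sum_{\be\in\sF}x^{|\be|}\le1$. On letting $x\uparrow1/\mu$, and
recalling that $1\le\mu\le\De$, we obtain \eqref{eq:claim}.
\end{proof}

\begin{lemma}\label{lem:dec1}
Let $T=2\De^{2M+1}$. A SAW with an exit at its initial vertex is the
concatenation of a (possibly empty) sequence of crossings, followed by a SAW of
length less than $T$. The spans of these crossings are non-increasing, and no
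value occurs more than $2M$ times.
\end{lemma}

\begin{proof}
Let $\pi=(\pi_0,\dots,\pi_n)$ have an exit $\la_0$ at $\pi_0$. We construct
times $0=t_0<t_1<\cdots$, and exits $\la_i$ of $\pi[t_i,n]$ at $\pi_{t_i}$,
stopping as soon as $n-t_i<T$. Suppose that $t_i$ and $\la_i$ have been found,
and that $n-t_i\ge T$. Let $s_i$ be the span of $\pi[t_i,n]$, noting that $s_i$
is non-increasing in $i$.

If $i=0$ or $s_i<s_{i-1}$, we select vertices $u^+$, $u^-$ as follows.
\begin{letlist}
\item If $s_i\ge1$, they are the last vertices of $\pi[t_i,n]$ in its highest
and lowest levels, respectively.
\item If $s_i=0$, they are vertices of $\pi[n-T,n]$ such that the pairwise
distances between $\pi_{t_i}$, $u^+$, $u^-$ exceed $2M$. Such vertices exist,
since two balls of radius $2M$ cannot cover $T+1$ vertices.
\end{letlist}
We then fix an ascent $\la^+$ from $u^+$ and a descent $\la^-$ from $u^-$. If
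instead $s_i=s_{i-1}$, we retain the $u^\pm$ and $\la^\pm$ of the previous step.

In all cases, $u^+$ and $u^-$ belong to $\pi[t_i,n]$, and lie in its highest and
lowest levels, respectively. For $s_i\ge1$, this is because the extreme levels
do not change while the span is constant. For $s_i=0$, it is because
$t_i\le n-T$.

If $\la_i$ is a lower exit, let $\la_{i+1}$ be the upper exit of $\pi[t_i,n]$
obtained from $\la^+$ by (E1). Otherwise, let it be the lower exit obtained from
$\la^-$. Let $\pi_{t_{i+1}}$ be its initial vertex. The exits $\la_i$ and
$\la_{i+1}$ are disjoint. Indeed, if $s_i\ge1$ they have no level in common, and
if $s_i=0$ they lie within distance $M$ of two different members of the triple
in (b). In particular, $t_{i+1}>t_i$. By (E2), $\pi[t_i,t_{i+1}]$ is a crossing
with span $s_i$, and $\la_{i+1}$ is an exit of $\pi[t_{i+1},n]$.

For given $s$, the vertices $\pi_{t_{i+1}}$ with $s_i=s$ are distinct, non-final
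vertices of a single pair $\la^+$, $\la^-$. There are at most $2M$ such
vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
By Lemma \ref{lem:normal}(c) and (E1), an $n$-step SAW $\pi$ has an exit at some
vertex $\pi_t$. By (E2), Lemma \ref{lem:dec1} applies to both $\pi[0,t]^{-1}$
and $\pi[t,n]$. Thus $\pi$ consists of, in order, a SAW of length less than $T$,
a sequence of crossings with non-decreasing spans, a sequence of crossings with
non-increasing spans, and a SAW of length less than $T$. Each span occurs at
most $2M$ times in each sequence.

Let $0<\eps\le1$ and $x=e^{-\eps}/\mu$. By Lemma \ref{lem:cross}, and since
length is at least span, $\sum_{\pi\in\sC_s(u)}x^{|\pi|}\le Ae^{-\eps s}$ for
every $u\in V$. We fix the multiplicities of the spans in the two sequences, sum
over the pieces from last to first, and then sum over the multiplicities. This
yields, for $v\in V$,
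\begin{align*}
\si_n(v)x^n
&\le\De^{2T}\prod_{s=0}^\oo\Bigl(\sum_{j=0}^{2M}(Ae^{-\eps s})^j\Bigr)^2\\
&\le\De^{2T}\prod_{s=0}^\oo(1+Ae^{-\eps s})^{4M}\le\De^{2T}e^{8MA/\eps},
\end{align*}
where we have used that $\sum_se^{-\eps s}\le2/\eps$. The choice $\eps=n^{-1/2}$
gives the theorem with $C_1=1+8MA+2T\log\De$.
\end{proof}

\section{Proof of Theorem \ref{thm:growth}}\label{sec:pfg}

Let $G\in\sQ_{\De,M}$ be unimodular, let $\Ga=\Aut(G)$, and write
$\tau_n=\max_{0\le m\le n}\si_m$. The theorem follows by iteration of the next
inequality.

\begin{proposition}\label{prop:double}
There exists $C_2=C_2(\De,M)$ such that, if $n\ge2$ and $|S_r(\id)|\ge n^7$,
then
$$
\tau_n^2\le\tau_{2n}\exp(C_2r^2\log n).
$$
\end{proposition}

Its proof also has three steps.
\begin{Alist}
\item (Lemma \ref{lem:exposed}) A finite set has many vertices from which a
random geodesic has a reasonable chance of escape.
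\item (Lemma \ref{lem:dec2}) A SAW may be cut into few pieces, each of which
allows simultaneous escapes from its two ends.
\item (Lemma \ref{lem:glue}) Such pieces may be joined at random to form a SAW.
\end{Alist}
Step A combines a last-exit decomposition with the averaging over geodesics that
is familiar from isoperimetric inequalities \cite{CSC}. The pieces of step B are
quantitative analogues of the doubly extendable SAWs of Grimmett, Holroyd, and
Peres \cite{GHP}.

Let $\ka=\De^{3M+1}$, which is at least the constant $M\De^{M-1}$ of Lemma
\ref{lem:mtp}(b). We have that $r\ge1$, $\tau_n\le\De^n$, and $\tau_{2n}\ge1$.
Thus the proposition is trivial, for suitable $C_2$, if $r\ge n$ or
$n<(7\ka)^4$. Since $n^7\le\De^{r+1}$, we may assume until the end of its proof
that
\begin{equation}\label{eq:range}
n\ge(7\ka)^4,\qq M\le r<n.
\end{equation}
We set
\begin{equation}\label{eq:param}
\de=\frac1{4\ka n},\qq \eta=\frac{\de^2}{n},\qq q=4\ka(r+1),\qq R=q(r+1).
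\end{equation}

Let $B(v)=S_r(v)\cap\Ga\id$. We claim that $|S_r(u)|\le\ka|B(v)|$ for all
$u,v\in V$. By \eqref{eq:dense}, we may suppose that $d_G(u,v)\le M$. Every
vertex of $S_r(u)$ is then within distance $2M$ of $S_{r-M}(v)$, and hence
within distance $3M$ of $B(v)$. The claim follows, and in particular
\begin{equation}\label{eq:balls}
|B(u)|\le\ka|B(v)|,\qq |B(v)|\ge n^7/\ka,\qq u,v\in V.
\end{equation}

An \emph{arm} from $v$ is the following random walk. Choose a target $z$
uniformly from $B(v)$. Starting from $v$, step repeatedly to a neighbour chosen
uniformly from those that are closer to $z$, and stop on reaching $z$. An arm is
a geodesic with length at most $r$, ending in $\Ga\id$. For $\g\in\Ga$, the
image under $\g$ of an arm from $v$ has the law of an arm from $\g v$.

For $a\in A\subseteq V$, we say that $a$ is \emph{exposed in $A$} if an arm from
$a$ avoids $A\setminus\{a\}$ with probability at least $\de$. Such $a$ is
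exposed in every subset of $A$ that contains it.

\begin{lemma}\label{lem:exposed}
If $1\le|A|\le2n$, at least $2|A|/q$ vertices are exposed in $A$.
\end{lemma}

\begin{proof}
For $x,a\in A$, let $p(x,a)$ be the probability that $a$ is the last vertex in
$A$ of an arm from $x$. Then $\sum_{a\in A}p(x,a)=1$. An arm has at most $r+1$
vertices. By Lemma \ref{lem:mtp}(b), with $f(u,v)$ the probability that an arm
from $u$ visits $v$,
\begin{equation}\label{eq:col}
\sum_{x\in A}p(x,a)\le\ka(r+1),\qq a\in A.
\end{equation}

For $z\in B(a)$, let $e_z(a)$ be the probability that an arm from $a$ avoids
$A\setminus\{a\}$, given that its target is $z$. If an arm from $x$ with target
$z$ visits $a$, then $z\in B(a)$, and its continuation has the law of an arm
from $a$ with target $z$. Therefore, if $a$ is not exposed,
$$
p(x,a)\le\frac1{|B(x)|}\sum_{z\in B(a)}e_z(a)
\le\frac{|B(a)|}{|B(x)|}\,\de\le\ka\de=\frac1{4n},
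$$
by \eqref{eq:balls}. Let $D$ be the set of exposed vertices. Since $|A|\le2n$,
we have $\sum_{a\in D}p(x,a)\ge\frac12$ for each $x\in A$. Sum over $x$ and use
\eqref{eq:col}, to find that $\frac12|A|\le\ka(r+1)|D|$.
\end{proof}

A SAW $\pi$ is called \emph{open} if $|\pi|\ge r+1$ and, for independent arms
$\al$ and $\om$ from its initial and final vertices, the walk $\al^{-1}\pi\om$
is self-avoiding with probability at least $\eta$. The reversal of an open SAW
is open.

\begin{lemma}\label{lem:dec2}
Every SAW of length at most $n$ is the concatenation of a SAW of length less
than $R$, at most $2q\log n$ open SAWs, and a further SAW of length less than
$R$.
\end{lemma}

\begin{proof}
Suppose first that $\pi=(\pi_0,\dots,\pi_m)$ is a SAW with $R\le m\le n$, and
that $\pi_0$ is exposed in $\pi$. Let $\al$ be a realization of an arm from
$\pi_0$ that meets $\pi$ only at $\pi_0$. The set $\pi\cup\al$ has at most
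$n+r+1\le2n$ vertices. By Lemma \ref{lem:exposed}, at least $2m/q$ of these are
exposed in it, and at most $r+1\le m/q$ of them lie on $\al$. Hence at least
$m/q$ of $\pi_1,\dots,\pi_m$ are exposed in $\pi\cup\al$. The largest index
$j(\al)$ of such a vertex satisfies $j(\al)\ge m/q\ge r+1$.

An arm from $\pi_0$ meets $\pi$ only at $\pi_0$ with probability at least $\de$.
Thus there exists $j$ such that, with probability at least $\de/n$, it does so
and in addition $j(\al)=j$. Given any such $\al$, an independent arm from
$\pi_j$ meets $\pi\cup\al$ only at $\pi_j$ with probability at least $\de$.
Therefore $\pi[0,j]$ is open. Moreover, $\pi_j$ is exposed in the remaining walk
$\pi[j,m]$, whose length is at most $me^{-1/q}$.

We repeat this operation until the remaining walk has length less than $R$. If
$k\ge1$ open SAWs are removed in all, then $e\le R\le ne^{-(k-1)/q}$, whence
$k\le q\log n$.

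Finally, let $\pi$ be any SAW with length $m\le n$. By Lemma \ref{lem:exposed},
some $\pi_t$ is exposed in $\pi$. Apply the above to $\pi[0,t]^{-1}$ and to
$\pi[t,m]$, leaving either walk uncut if its length is less than $R$.
\end{proof}

In order to join open SAWs, we move them by random automorphisms. For
$y\in\Ga\id$, the group $\Stab_y$ is compact in the topology of pointwise
convergence. For $z\in\Ga\id$, let $\theta_{y,z}=\g\zeta$, where $\g\in\Ga$
satisfies $\g y=z$, and $\zeta$ is distributed according to the Haar probability
measure of $\Stab_y$. By the invariance and uniqueness of Haar measure, the law
of $\theta_{y,z}$ does not depend on the choice of $\g$, and we have the
equalities in law
\begin{equation}\label{eq:haar}
\g'\theta_{y,z}\overset{\mathrm d}=\theta_{y,\g'z}\quad(\g'\in\Ga),\qq
\theta_{y,z}^{-1}\overset{\mathrm d}=\theta_{z,y}.
\end{equation}

\begin{lemma}\label{lem:place}
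Let $X,Y\subseteq V$ each have at most $6n$ vertices, and let $y\in\Ga\id$,
$v\in V$. Choose $z$ uniformly from $B(v)$, and then sample $\theta_{y,z}$. The
probability that $\theta_{y,z}Y$ meets $X$ is at most $36\ka^2/n^5$.
\end{lemma}

\begin{proof}
Fix $u\in Y$. Let $f(z,x)$ be the probability that $\theta_{y,z}u=x$ if
$z\in\Ga\id$, and let $f(z,x)=0$ otherwise. By \eqref{eq:haar}, $f$ is
$\Ga$-invariant, and $\sum_xf(z,x)\le1$. By Lemma \ref{lem:mtp}(b),
$\sum_zf(z,x)\le\ka$ for every $x$. On summing over $u\in Y$ and $x\in X$, we
find that the required probability is at most $\ka|X||Y|/|B(v)|$. Now use
\eqref{eq:balls}.
\end{proof}

Let $g_m$ be the maximum over $v\in V$ of the number of open $m$-step SAWs from
$v$.

\begin{lemma}\label{lem:glue}
If $k\ge1$ and $m_1+\dots+m_k\le2n$, then
$$
\prod_{i=1}^kg_{m_i}\le2\left(\frac{2r\De^{2r}}{\eta}\right)^k\tau_{2n}.
$$
\end{lemma}

\begin{proof}
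We may assume that every $g_{m_i}$ is positive. Then $m_i\ge r+1\ge2$, so that
\begin{equation}\label{eq:size}
k\le n,\qq\sum_{i=1}^k(m_i+2r+1)\le6n.
\end{equation}

\emph{The random construction.} Choose $v_i$ such that the set $\sA_i$ of open
$m_i$-step SAWs from $v_i$ has cardinality $g_{m_i}$. Let $Q_i$ be the law of
the triple $(\al^i,\pi^i,\om^i)$, where $\pi^i$ is uniform on $\sA_i$ and, given
$\pi^i$, the walks $\al^i$, $\om^i$ are independent arms from its initial and
final vertices. Since the initial vertex is always $v_i$, the arm $\al^i$ is
independent of $(\pi^i,\om^i)$ under $Q_i$. Let
$$
W_i=(\al^i)^{-1}\pi^i\om^i,
$$
and let $y_i,z_i\in\Ga\id$ be the initial and final vertices of $W_i$. Let $P_i$
be $Q_i$ conditioned on the event that $W_i$ is self-avoiding. The members of
$\sA_i$ are open, so that $P_i\le Q_i/\eta$.

Sample the $k$ triples independently with laws $P_1,\dots,P_k$. Given these,
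sample independent automorphisms $\theta_2,\dots,\theta_k$, with $\theta_i$
distributed as $\theta_{y_i,z_{i-1}}$. Let $\phi_1$ be the identity, and
$\phi_i=\phi_{i-1}\theta_i$. Thus $\phi_iW_i$ starts where $\phi_{i-1}W_{i-1}$
ends. We write $\PP$ for the law of this construction, $\PP_i$ for the law when
$P_i$ alone is replaced by $Q_i$, and $\PP_*$ for the law when every $P_i$ is so
replaced. Then
\begin{equation}\label{eq:dom}
\PP\le\eta^{-1}\PP_i,\qq\PP\le\eta^{-k}\PP_*.
\end{equation}

\emph{Intersections.} For $2\le i\le k$, let
$$
X_i=\phi_{i-1}(\al^{i-1}\cup\pi^{i-1})\cup\bigcup_{j\le i-2}\phi_jW_j,
$$
and consider the events
$$
E_i=\{\phi_iW_i\cap X_i\ne\es\},\qq
E_i'=\{\phi_i(\pi^i\cup\om^i)\cap\phi_{i-1}\om^{i-1}\ne\es\}.
$$
By \eqref{eq:size}, each of the sets appearing here has at most $6n$ vertices.

Under $\PP_{i-1}$, condition on all triples other than the $(i-1)$th, on
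$\al^{i-1}$ and $\pi^{i-1}$, and on $\theta_2,\dots,\theta_{i-1}$. This
determines $W_i$, $y_i$, $\phi_{i-1}$, and $X_i$. None of these variables was
sampled using $\om^{i-1}$, so that $z_{i-1}$ is conditionally uniform on $B(v)$,
where $v$ is the final vertex of $\pi^{i-1}$. Now $E_i$ is the event that
$\theta_iW_i$ meets $\phi_{i-1}^{-1}X_i$. By Lemma \ref{lem:place},
$\PP_{i-1}(E_i)\le36\ka^2/n^5$.

Under $\PP_i$, condition on the $(i-1)$th triple and on $\pi^i$, $\om^i$. Then
$y_i$ is conditionally uniform on $B(v_i)$ and, given $y_i$, the automorphism
$\theta_i^{-1}$ is distributed as $\theta_{z_{i-1},y_i}$, by \eqref{eq:haar}.
Now $E_i'$ is the event that $\theta_i^{-1}\om^{i-1}$ meets $\pi^i\cup\om^i$. By
Lemma \ref{lem:place}, $\PP_i(E_i')\le36\ka^2/n^5$.

Let $\Omega$ be the event that every $W_i$ is self-avoiding, and that none of
the $E_i$, $E_i'$ occurs. By \eqref{eq:range}, \eqref{eq:param},
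\eqref{eq:size}, and \eqref{eq:dom},
\begin{equation}\label{eq:half}
1-\PP(\Omega)\le\frac{2n}{\eta}\cdot\frac{36\ka^2}{n^5}
=\frac{1152\ka^4}{n}\le\frac12.
\end{equation}

\emph{Counting.} Write $\xi^i=\phi_i\pi^i$. On $\Omega$, the SAWs $\phi_jW_j$
and $\phi_iW_i$ are disjoint if $j\le i-2$, and
$$
\phi_{i-1}W_{i-1}\cap\phi_iW_i\subseteq
\phi_{i-1}(\om^{i-1}\setminus\pi^{i-1})\cap\phi_i(\al^i\setminus\pi^i).
$$
The walks $\phi_{i-1}\om^{i-1}$ and $\phi_i\al^i$ have the same final vertex.
Link $\xi^{i-1}$ to $\xi^i$ by following the first of these until it first meets
the second, and then following the second backwards. By the above, the interiors
of these links are disjoint from one another and from all the $\xi^j$. We obtain
a SAW from $v_1$ that traverses $\xi^1,\dots,\xi^k$ in order, separated by links
with lengths between $1$ and $2r$.

This SAW and the lengths of its links determine $(\xi^1,\dots,\xi^k)$. There are
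at most $(2r)^k$ choices for these lengths. Each choice fixes the total length,
which is at most $2n+2rk$, and leaves at most $\De^{2rk}\tau_{2n}$ choices for
the SAW. Thus $(\xi^1,\dots,\xi^k)$ takes at most $(2r\De^{2r})^k\tau_{2n}$
values on $\Omega$.

Under $\PP_*$, the walk $\pi^i$ is independent of
$(\xi^1,\dots,\xi^{i-1},\phi_i)$, since the latter variables involve the $i$th
triple only through $\al^i$. Given these variables, $\xi^i$ is therefore uniform
on $\phi_i\sA_i$. It follows that each value of $(\xi^1,\dots,\xi^k)$ has
$\PP_*$-probability at most $1/\prod_ig_{m_i}$. By \eqref{eq:dom} and
\eqref{eq:half},
$$
\frac12\le\PP(\Omega)\le\eta^{-k}\PP_*(\Omega)
\le\frac{(2r\De^{2r})^k\tau_{2n}}{\eta^k\prod_ig_{m_i}},
$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:double}]
Let $k_0=\lfloor2q\log n\rfloor$. By Lemma \ref{lem:dec2},
$$
\tau_n\le\De^{2R}\sum_{(m_1,\dots,m_k)}\ \prod_{i=1}^kg_{m_i},
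$$
where the sum is over sequences of positive integers with $0\le k\le k_0$ and
$\sum_im_i\le n$. There are at most $(n+1)^{k_0}$ such sequences. By Lemma
\ref{lem:glue} applied to the doubled sequence $(m_1,\dots,m_k,m_1,\dots,m_k)$,
the square of each summand is at most $2(2r\De^{2r}/\eta)^{2k_0}\tau_{2n}$. This
holds trivially when $k=0$. Hence
$$
\tau_n^2\le2\De^{4R}\left(\frac{2r(n+1)\De^{2r}}{\eta}\right)^{2k_0}\tau_{2n}.
$$
With constants depending only on $\De$ and $M$, we have that $R=\O(r^2)$ and
$k_0=\O(r\log n)$. The logarithm of the term in parentheses is $\O(r+\log n)$,
which is $\O(r)$ since $n^7\le\De^{r+1}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By Proposition \ref{prop:double}, for $m\ge2$,
$$
\log\tau_m\le\tfrac12\log\tau_{2m}+\tfrac12C_2\rho(m)^2\log m.
$$
We apply this with $m=n,2n,\dots,2^{l-1}n$, to obtain
$$
\log\si_n\le\log\tau_n\le2^{-l}\log\tau_{2^ln}
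+C_2\sum_{j=0}^{l-1}2^{-j}\rho(2^jn)^2\log(2^jn).
$$
Since $\si_m^{1/m}\to\mu\ge1$, we have that $\tau_m^{1/m}\to\mu$. The first term
on the right side therefore tends to $n\log\mu$ as $l\to\oo$, and
\eqref{eq:growth} is proved. Parts (a) and (b) follow on substituting
$\rho(m)=\O(m^{7/d})$ and $\rho(m)=\O(\log m)$, respectively. The series
converges in the first case because $d>14$.
\end{proof}

\end{document}
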